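\documentclass[a4paper,11pt,oneside]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,mathtools}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\pardeg}{pardeg}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\KK}{\mathbb K}
\newcommand{\EE}{\mathbb E}
\newcommand{\db}{\bar\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\g}{\mathfrak g}
\newcommand{\m}{\mathsf m}
\newcommand{\cG}{\mathcal G}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cO}{\mathcal O}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cV}{\mathcal V}

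\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{Finite Energy Instantons on $\C\times\Sigma$ and Parabolic Bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify the finite energy instantons on the product of the complex plane with a compact Riemann surface $\Sigma$, in every rank and genus, allowing reducible limits at infinity. They correspond to polystable parabolic bundles on $\PP^1\times\Sigma$ which are also polystable on each infinitesimal neighbourhood, of order less than one, of the fibre at infinity.

This settles a conjecture stated by Wehrheim, with the correction that parabolic structures must be allowed. The condition at infinity comes from Lam's family Hermite--Einstein equation. The same proof applies to $\R\times S^1\times\Sigma$, where it extends a correspondence conjectured by Donaldson and proved by Owens to all ranks and to reducible limits.
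\end{abstract}

\maketitle

\section{Introduction}

On a compact K\"ahler surface, anti-self-dual connections correspond to polystable holomorphic bundles \cite{Don85,UY}. On a complete surface, one expects instantons of finite energy to correspond to bundles on a compactification, subject to a condition along the divisor at infinity. Let $\Sigma$ be a compact Riemann surface. Wehrheim \cite{Weh} proved that the energy of an instanton on $\C\times\Sigma$ is quantised, and gave this as evidence for the conjecture that finite energy $SU(2)$-instantons correspond to holomorphic bundles on $\PP^1\times\Sigma$.

In this paper we find the precise correspondence, and prove it in all ranks. The difficulty is that the instanton may approach a reducible flat connection on $\Sigma$, where the moduli space is singular. To treat this we use the idea behind the \emph{family Hermite--Einstein equation} of Lam \cite{Lam}.

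\subsection{Instantons and parabolic bundles}

Give $\Sigma$ a K\"ahler form $\omega_\Sigma$ of area one. Let $B$ be the complement of a non-empty finite set of \emph{punctures} in a compact connected Riemann surface $\bar B$. We assume that each puncture has a coordinate $z=e^{-\zeta}$, $\zeta=t+i\theta$, in which the K\"ahler form $\omega_B$ is a constant multiple of
\[e^{2\kappa t}\,dt\wedge d\theta,\qquad \kappa\ge0.\]
The \emph{rate} $\kappa$ may depend on the puncture. The plane has one puncture, of rate $1$, and the cylinder has two, of rate $0$. Put $X=B\times\Sigma$, with the product metric.

Let $E\to X$ be a Hermitian bundle of rank $n$ whose restriction to $\Sigma$ has slope $\mu$. We call $\mu$ the \emph{fibre slope}. A unitary connection with curvature $F$ is an \emph{instanton} if
\[F^\circ=F+2\pi i\mu\,\omega_\Sigma\id\]
is anti-self-dual, and its \emph{energy} is $\int_X|F^\circ|^2$. For $\mu=0$ these are the usual notions. An instanton makes $E$ a holomorphic bundle.

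Near a puncture, a parabolic bundle on $\bar B\times\Sigma$ is described by a family
\[D(\zeta)=D_\infty+\sum_{\gamma>0}z^\gamma D_\gamma\]
of Dolbeault operators on $\Sigma$, whose exponents are differences of parabolic weights modulo $\Z$. We call it \emph{admissible} if, at each puncture, $D_\infty$ is semistable and the truncation of $D$ at order $\gamma$ is polystable for all $0\le\gamma<\kappa$. Here a truncation is polystable if each of its subbundles of slope $\mu$ has a complement. Stability of the parabolic bundle is tested by subsheaves of fibre slope $\mu$, using the parabolic degree along $\bar B$. Full definitions are given in Section~\ref{sec:parabolic}.

\subsection{Motivation}

Two observations lie behind the problem and the definition of admissibility.

\begin{enumerate}[(i)]
\item Instantons on $\C\times\Sigma$ are among the bubbles which form when $\Sigma$ is collapsed, as in the work of Dostoglou--Salamon \cite{DS} on the Atiyah--Floer conjecture. For $SU(2)$, reducible flat connections cannot be avoided.
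\item Lam considers a family of polystable bundles, deformed by $sa+O(s^2)$, with the metric on the base scaled by $k$. The fibre Laplacian cannot remove the part of the mean curvature lying in the holomorphic endomorphisms of the fibres. To leading order, this part vanishes when
\begin{equation}\label{eq:lam}
p(i\Lambda_HF)+\lambda\,\nu(a)=0,\qquad\lambda=ks^2.
\end{equation}
Here $p$ is the projection to these endomorphisms, $\Lambda_H$ is the horizontal contraction, and $\nu$ is the quadratic moment map, which we normalise to be Hermitian. An end of $X$ is an adiabatic limit with $k=e^{2\kappa t}$. A term of order $\gamma$ has $s=e^{-\gamma t}$, and so has coupling $\lambda=e^{2(\kappa-\gamma)t}$. If $\gamma<\kappa$, the coupling diverges and forces $\nu(a)=0$, which is a polystability condition. If $\gamma\ge\kappa$, the horizontal curvature can absorb the moment map.
\end{enumerate}

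\subsection{Results}

Our main result is the following correspondence.

\begin{theorem}[Theorem~\ref{thm:main}]\label{thm:intro-main}
The growth rates of holomorphic sections define a bijection between
\begin{enumerate}[(i)]
\item gauge equivalence classes of finite energy instantons on $B\times\Sigma$, of rank $n$ and fibre slope $\mu$, and
\item isomorphism classes of admissible polystable parabolic bundles on $\bar B\times\Sigma$, of rank $n$, fibre slope $\mu$ and parabolic degree zero.
\end{enumerate}
\end{theorem}

No rate of decay is assumed for the curvature, and no condition is placed on the limit. Most of the work lies in passing from (i) to (ii). We argue by induction on the rank, and this requires a statement for metrics which solve the equation only up to an integrable error.

\begin{theorem}[Theorem~\ref{thm:extension}]\label{thm:intro-ext}
Let $(E,h)$ be a Hermitian holomorphic bundle on an end of $X$. Suppose that $F^\circ\in L^2$, that $\Lambda F^\circ\in L^1$, and that $F^\circ$ and its covariant derivatives are bounded. Then $h$ determines a parabolic extension of $E$, whose graded bundle at infinity is semistable.
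\end{theorem}

In two cases the answer involves only ordinary bundles.

\begin{corollary}\label{cor:plane}
Let $B=\C$.
\begin{enumerate}[(i)]
\item If $n$ and $n\mu$ are coprime, finite energy instantons correspond to holomorphic bundles on $\PP^1\times\Sigma$ which are stable on $\{\infty\}\times\Sigma$, taken up to twisting by $\cO_{\PP^1}(1)$.
\item Finite energy $SU(n)$-instantons whose parabolic weights vanish correspond to holomorphic bundles on $\PP^1\times\Sigma$ with trivial determinant, which are polystable on $\{\infty\}\times\Sigma$ and polystable in the sense of Definition~\ref{def:stable}.
\end{enumerate}
\end{corollary}

In general the weights cannot be omitted. In every genus at least two, Example~\ref{ex:interval} gives an interval of inequivalent $SU(2)$-instantons with the same underlying algebraic bundle on $\C\times\Sigma$. It also shows that admissibility is stronger than polystability of $D_\infty$.

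\subsection{Relation to prior work}

When $\Sigma$ is a flat torus, instantons on $\C\times\Sigma$ are doubly periodic. Biquard--Jardim \cite{BJ} proved a correspondence with parabolic bundles in rank two, assuming quadratic decay of the curvature. Mochizuki \cite{Moc14} determined the asymptotics and the filtered extension in any rank, assuming only finite energy. In that case the equation at infinity reduces to Hitchin's equation, so the theory of wild harmonic bundles is available. We know of no earlier classification in higher genus which allows reducible limits. For vortices on $\C$ with finite-dimensional target, Venugopalan--Woodward \cite{VW} gave a classification when all semistable points are stable.

On the cylinder, a correspondence was conjectured by Donaldson. After work of Guo \cite{Guo}, it was proved by Owens \cite{Owe} in rank two, for bundles which are stable at infinity. On asymptotically cylindrical K\"ahler manifolds of any dimension, there are existence theorems of Jacob--Walpuski \cite{JW} for bundles which are stable at infinity, and of Zhang \cite{Zha} for bundles which are polystable there. For $\kappa=0$, Theorem~\ref{thm:intro-main} shows that on our surfaces the exact condition at infinity is semistability.

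From \cite{Lam} we take the quadratic expansion of the projected curvature, its balance against the horizontal curvature, and the removal of the other components by the fibre Laplacian. These give both our model metrics and the necessity of admissibility. We apply them once for each exponent below $\kappa$, passing each time to a slice for a smaller stabiliser, as in Kirwan's partial desingularisation \cite{Kir}. The logarithmic factor in the model follows Simpson \cite{Sim90}. The passage from a model to a solution is the argument of Donaldson and Simpson \cite{Don92,Sim88}, in the form used on open manifolds by Mochizuki \cite{Moc20}. The extension theorem uses Faltings' cohomological criterion for semistability \cite{Fal} and the resulting Szeg\H{o} kernels, for which see \cite{BB}.

\subsection{Outlook}

Our correspondence is a bijection of sets, and we do not compare topologies on the two sides. We expect admissibility to be the right condition also when $\Sigma$ is replaced by a K\"ahler manifold of higher dimension, but our proof of Theorem~\ref{thm:intro-ext} is specific to curves.

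\subsection{Outline}

Section~\ref{sec:prelim} collects comparison principles, and Section~\ref{sec:parabolic} defines admissibility and stability. In Section~\ref{sec:model} we use deformation theory to build model metrics. We prove Theorem~\ref{thm:intro-ext} in Section~\ref{sec:extension}, and Theorem~\ref{thm:intro-main} and Corollary~\ref{cor:plane} in Section~\ref{sec:correspondence}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Mean curvature}

For a Hermitian holomorphic bundle on $X$, write
\[K=i\Lambda F^\circ=K_V+K_H,\]
where $K_V$ and $K_H$ are the contractions along $\Sigma$ and along $B$. Instantons are the Chern connections with $K=0$. For a bundle over $B$ we write $K=i\Lambda F$. On functions, $\Delta=i\Lambda\partial\db$.

Let $S\subset E$ be a smooth subbundle with orthogonal projection $\pi$. Put $b'=\pi\circ\db\circ(1-\pi)$ and $b''=(1-\pi)\circ\db\circ\pi$. By the Gauss equation, the projected connection on $S$ satisfies
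\begin{equation}\label{eq:gauss}
\tr K^S=\tr(\pi K)-|b'|^2+|b''|^2 .
\end{equation}
If $S$ is holomorphic, then $b''=0$ and $|b'|=|\db\pi|$.

Given two metrics $h_0$ and $h=h_0e^s$, let $\lambda_1\ge\dots\ge\lambda_n$ be the eigenvalues of $s$. Put $\sigma_j=\lambda_1+\dots+\lambda_j$ and $d(h,h_0)=\max|\lambda_j|$.

\begin{lemma}\label{lem:subharmonic}
If $v$ is $\sigma_j$ or $d(h,h_0)$, then $\Delta v\ge-C(|K_h|+|K_{h_0}|)$ as distributions.
\end{lemma}

\begin{proof}
The function $e^{\sigma_j}$ is the maximum of $|\xi(e)|^2|e|_{h_0}^{-2}|\xi|_h^{-2}$ over $e\in\Lambda^jE$ and $\xi\in\Lambda^jE^*$. Extend a maximising pair at a point to holomorphic sections whose covariant derivatives, for $h_0$ and $h$ respectively, vanish there. Since $\log|\xi(e)|^2$ is pluriharmonic, we obtain a smooth lower barrier for $\sigma_j$ which satisfies the inequality at that point. For $d$, take the maximum of $\sigma_1$ and its analogue with the two metrics exchanged.
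\end{proof}

\begin{theorem}[{\cite{Don92}}]\label{thm:dirichlet}
For a holomorphic bundle on a compact K\"ahler manifold with non-empty boundary, and a constant $c$, the equation $i\Lambda F_h=c\id$ has a unique smooth solution with any given smooth boundary values.
\end{theorem}

We also use the interior estimates for this equation \cite[Appendix C]{JW}: a sequence of solutions at locally bounded distance from a fixed metric has a subsequence converging in $C^\infty_{\mathrm{loc}}$.

\subsection{Potential theory on an end}

Let $Z=\{t\ge t_0\}$ be an end of $B$. We increase $t_0$ freely. A finite cover of $Z$ is again an end, whose rate is multiplied by the degree. A quantity is \emph{moderate} if it is $O(e^{Ct})$ for some $C$. Integrals over $Z$ use $\omega_B$, and we note that the measure $(\Delta v)\omega_B$ does not depend on $\kappa$.

\begin{lemma}\label{lem:potential}
Let $f\in L^1(Z)$.
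\begin{enumerate}[(i)]
\item If $f$ is moderate, its Dirichlet Green potential $\varphi$, which solves $\Delta\varphi=-f$, is $o(t)$.
\item If $v\in L^1_{\mathrm{loc}}$ satisfies $v\le Ct$ and $\Delta v\ge-f$, then $\Delta v$ is a finite measure, and the derivative of the circle mean $\bar v(t)$ has a finite limit.
\item If in addition $|v|\le Ct$ and $|dv|$ is moderate, then $v/t$ converges uniformly to a constant.
\end{enumerate}
\end{lemma}

\begin{proof}
The Green function of the half-cylinder satisfies
\[0\le G(\zeta,\zeta')\le C\bigl(1+\min(t,t')+\log^+\operatorname{dist}(\zeta,\zeta')^{-1}\bigr).\]
Fix $N$ large, and consider the disc of radius $e^{-Nt}$ about $\zeta$. It contributes $O(1)$ to $\varphi(\zeta)$. Outside it, $G/t$ is bounded, and tends to zero for fixed $\zeta'$. Dominated convergence gives (i).

In (ii), $\bar v'$ is the sum of an increasing function and a convergent one. Since $\bar v\le Ct$, it has a finite limit, and this bounds the mass of $\Delta v$.

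In (iii), write $v$ as a harmonic function plus the Green potential of a finite measure, and average over the same disc. This changes $v$ by $O(1)$ and fixes the harmonic part. The averaged potential is $o(t)$, again by dominated convergence. So the harmonic part is $O(t)$, and hence equals $ct+O(1)$.
\end{proof}

\subsection{Regular bundles on an end}

\begin{definition}
A Hermitian holomorphic bundle $(\cV,k)$ on $Z$ is \emph{regular} if $\cV$ has a flat metric $k_\infty$ with $d(k,k_\infty)=o(t)$.
\end{definition}

Diagonalising the holonomy of $k_\infty$ then gives an orthogonal holomorphic frame $e_i$ with $|e_i|_{k_\infty}=|z|^{c_i}$ and $0\le c_i<1$.

\begin{lemma}\label{lem:regular}
Each of the following implies that $(\cV,k)$ is regular.
\begin{enumerate}[(i)]
\item The curvature of $k$ is moderate and integrable.
\item For each $\eps>0$, on some finite cover, $k$ lies within $\eps t+O(1)$ of a regular metric.
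\item $\db_\cV=\db_1+b$, where $(\cV,\db_1,k)$ is regular, $b$ is moderate, and $\int_Ze^{\delta t}|b|^2<\infty$ for some $\delta>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $k_R$ be the flat metric on $\{t_0\le t\le R\}$ which equals $k$ on the boundary. In case (i), Lemma~\ref{lem:subharmonic} gives $d(k,k_R)\le C\varphi$, where $\varphi=o(t)$ is the Green potential of $|K_k|$. A subsequential limit is the required flat metric.

In case (ii), we have flat metrics $k^\eps$, each on an end of a cover, with $d(k,k^\eps)\le2\eps t+C_\eps$. Choose $t_0$ so that $k^1$ is defined for $t\ge t_0$. The maximum principle for $d(k_R,k^1)$ bounds $k_R$ on compact sets. Applied next to $d(k_R,k^\eps)$, it gives $d(k_R,k^\eps)\le2\eps t+C'_\eps$, uniformly in $R$. So any subsequential limit lies within $o(t)$ of $k$.

In case (iii), after decreasing $\delta$ we may assume that $k$ is flat for $\db_1$. By interpolation, $b\in e^{-\delta t}L^p$ on the cylinder, for some $p>2$ and all small $\delta>0$. For such $\delta$, the operator $\db_1\colon e^{-\delta t}W^{1,p}\to e^{-\delta t}L^p$ on endomorphisms is invertible over the full cylinder. Cut $b$ off so that it is supported far along the end. Then $\db_1\xi=-b(1+\xi)$ has a solution by the contraction principle. The map $1+\xi$ intertwines the two holomorphic structures near infinity, and tends to the identity.
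\end{proof}

\section{Parabolic bundles and polystability at infinity}\label{sec:parabolic}

A \emph{parabolic bundle} $E_*$ is a holomorphic bundle $\bar E$ on $\bar B\times\Sigma$ together with, over each puncture, a flag of holomorphic subbundles labelled by weights in $[0,1)$. Smaller subbundles have larger weights. We write $E=\bar E|_X$, and $\Gr E_*$ for the graded bundle of the flag at a given puncture.

\subsection{Presentations}

Near a puncture, a partition of unity on $\Sigma$ identifies $\bar E$ with the pullback of a smooth bundle $\EE\to\Sigma$, holomorphically in $z$. Choose a metric $h_\Sigma$ on $\EE$, split the flag orthogonally, and let $\mathsf w$ act on each summand by its weight. We conjugate the fibre Dolbeault operators by $z^{\mathsf w}$. This gives a bounded holomorphic family $D(\zeta)$ on a half-plane, with
\[D(\zeta+2\pi i)=\m D(\zeta)\m^{-1},\qquad \m=e^{-2\pi i\mathsf w}.\]
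We call such a family a \emph{presentation}, and any family transforming in this way \emph{equivariant}. Bounds on holomorphic families are understood in $C^\infty(\Sigma)$.

On each eigenspace of $\m$, an equivariant holomorphic family is a real power of $z$ times a holomorphic function of $z$. Thus if it is $O(e^{o(t)})$, it is bounded and has an expansion in powers $e^{-\gamma\zeta}$. The exponents lie in the discrete set $\Gamma$ of non-negative numbers congruent modulo $\Z$ to a difference of weights. In particular $D(\zeta)$ tends to a limit $D_\infty$, which is the Dolbeault operator of $\Gr E_*$. Two presentations define the same parabolic bundle exactly when they differ by an equivariant holomorphic gauge transformation which is bounded, with bounded inverse.

\begin{definition}
A metric $h$ on $E$ is \emph{adapted} to $E_*$ if $d(h,h_\Sigma)=o(t)$ in a presentation at each puncture.
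\end{definition}

By the preceding remarks, a metric is adapted to at most one parabolic extension of $E$.

\subsection{Admissibility and stability}

\begin{definition}\label{def:admissible}
A \emph{subbundle of order $\gamma$} is an equivariant holomorphic family of smooth subbundles $S(\zeta)\subset\EE$ of slope $\mu$, which converges as $t\to\infty$ and is preserved by $D(\zeta)$ up to $o(e^{-\gamma t})$. A \emph{complement} of $S$ is a subbundle of order $\gamma$ whose limit is complementary to that of $S$.

We call $E_*$ \emph{admissible} if, at each puncture, $\Gr E_*$ is semistable and every subbundle of order $\gamma\in[0,\kappa)$ has a complement.
\end{definition}

This does not depend on the presentation, and involves only finitely many terms of its expansion. For $\kappa=0$ it says that $\Gr E_*$ is semistable. Direct summands of an admissible bundle are admissible, since the projection onto $S$ along a complement can be restricted to a summand containing $S$.

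For a saturated subsheaf $\bar S\subset\bar E$ and a general point $x\in\Sigma$, let $\pardeg\bar S$ be the degree of $\bar S$ on $\bar B\times\{x\}$ plus the sum of its induced weights.

\begin{definition}\label{def:stable}
Suppose that $\pardeg E_*=0$. Then $E_*$ is \emph{stable} if $\pardeg\bar S<0$ for every saturated subsheaf of fibre slope $\mu$ with $0<\rk\bar S<n$. It is \emph{polystable} if it is a direct sum of stable parabolic bundles of fibre slope $\mu$ and parabolic degree zero.
\end{definition}

A subbundle of order $\gamma$ is a graph over its limit, so we may make it constant by a change of presentation. The next lemma detects a complement from a single sequence of fibres.

\begin{lemma}\label{lem:split}
Let $S$ be a constant subbundle of order $\gamma$, let $h$ be adapted, and define $b'$ using $h$. Suppose that $\|b'\|_{L^2(\Sigma)}\le e^{-(\gamma+\delta)t_i}$ at points $\zeta_i$ with $t_i\to\infty$, for some $\delta>0$. Then $S$ has a complement.
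\end{lemma}

\begin{proof}
Let $Q$ be the $h_\Sigma$-orthogonal complement of $S$, and write
\[D=\begin{pmatrix}D_S&b\\c&D_Q\end{pmatrix},\qquad Lf=D_Sf-fD_Q .\]
Since $\Gamma$ is discrete, we may assume that $c=O(e^{-(\gamma+\delta)t})$. The failure of the graph of $f\colon Q\to S$ to be $D$-invariant is $Lf+b-fcf$. At $\zeta_i$, the $h$-orthogonal complement of $S$ is the graph of a map $f_i$ of size at most $e^{o(t_i)}$. Hence $Lf_i+b=o(e^{-\gamma t_i})$ in $L^2$, and $\|f_i\|_{W^{1,2}}\le e^{o(t_i)}$. It suffices to find a bounded equivariant holomorphic $f$ with $Lf+b=o(e^{-\gamma t})$.

The limit $L_\infty\colon W^{1,2}\to L^2$ is Fredholm. Eliminating its invertible block reduces $L$ to a finite matrix from $\ker L_\infty$ to $\operatorname{coker}L_\infty$. Choose eigenbases for $\m$, and apply Gaussian elimination, always with a pivot of least order. This diagonalises the matrix by equivariant operations which are bounded, with bounded inverses. We are left with scalar equations $lf+b=o(e^{-\gamma t})$, where $l$ may be zero.

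If $b$ has order greater than $\gamma$, take $f=0$. Otherwise $|l(\zeta_i)f_i|\ge|b(\zeta_i)|/2$ for large $i$. Then the order of $l$ is at most that of $b$, and we take $f=-b/l$. In the original variables $Lf+b$ takes values in the smooth finite-dimensional space $\operatorname{coker}L_\infty$, so elliptic regularity gives the bounds in $C^\infty$.
\end{proof}

\section{Deformation theory and model metrics}\label{sec:model}

In this section we work on one end, and construct metrics which solve the instanton equation up to an integrable error.

\subsection{Chains of first order deformations}

Fix $(\EE,h_\Sigma)$. For a Dolbeault operator $D$ on $\EE$, write $K_V(D)$ for the mean curvature of its Chern connection minus $2\pi\mu$. Let $\xi$ be a $D$-parallel Hermitian endomorphism whose eigenbundles have slope $\mu$. For every $(0,1)$-form $x$ with values in $\End\EE$,
\begin{equation}\label{eq:quadratic}
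\int_\Sigma\tr\bigl(\xi\,K_V(D+x)\bigr)=\langle[\xi,x],x\rangle_{L^2}.
\end{equation}
Indeed, the constant term vanishes by Chern--Weil theory and the linear term by Stokes' theorem. This is the expansion from \cite[Section 3]{Lam} which underlies \eqref{eq:lam}.

Suppose that $K_V(a_0)=0$. Let $\g_0$ be the algebra of $a_0$-holomorphic endomorphisms, all of which are parallel, and let $N_0$ be the space of harmonic $(0,1)$-forms with values in $\End\EE$. Given $\g_j$ and $N_j$, define $\nu_j\colon N_j\to\g_j$ by
\[\int_\Sigma\tr(\xi\,\nu_j(x))=\langle[\xi,x],x\rangle\qquad(\xi\in\g_j).\]
If $a_{j+1}\in N_j$ satisfies $\nu_j(a_{j+1})=0$, put
\[\g_{j+1}=\{\xi\in\g_j:[\xi,a_{j+1}]=0\},\qquad N_{j+1}=N_j\cap[\g_j,a_{j+1}]^\perp .\]
We call such a sequence $a_0,a_1,\dots$ a \emph{chain}. Because the moment maps vanish, each $\g_j$ is closed under adjoints, and so is a product of matrix algebras. The space $N_j$ is a bimodule over it. Thus an element of $N_j$ is a quiver representation, and the group $G_j$ of units of $\g_j$ acts by change of basis.

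For $j=-1$, we let $\g_{-1}$ consist of all smooth endomorphisms, let $N_{-1}$ be the set of semistable Dolbeault operators, and put $\nu_{-1}=K_V$. The following standard facts then hold for all $j\ge-1$.

\begin{enumerate}[(A)]
\item The map $(\xi,x)\mapsto e^\xi\cdot(a_{j+1}+x)$, for $\xi\in\g_j\ominus\g_{j+1}$ and $x\in N_{j+1}$, is a local biholomorphism onto a neighbourhood of $a_{j+1}$ in $N_j$. It commutes with all unitary symmetries of the data.
\item After acting by $G_j$, any $y\in N_j$ can be written as $y^{\mathrm{gr}}+y^-$, with $\nu_j(y^{\mathrm{gr}})=0$. Here there is a Hermitian $\eta\in\g_j$, with constant even integer eigenvalues, which fixes $y^{\mathrm{gr}}$ and for which $y^-$ has negative weights. If $y$ is semisimple, then $y^-=0$.
\end{enumerate}
Fact (A) is the inverse function theorem, applied in Sobolev spaces when $j=-1$. In (B), $\eta$ splits the socle filtration, and one applies the theorem of King \cite{Kin} or of Narasimhan--Seshadri \cite{NS} to the semisimple graded object.

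If the previous terms of the chain and $y$ are eigenvectors for $\m$, all choices in (B) can be made to commute with $\m$. For $j=-1$, treat each eigenbundle separately. For $j\ge0$, the socle filtration is $\m$-invariant. The metrics solving the moment map equation form a closed convex set in a symmetric space of non-positive curvature, so the compact group generated by $\m$ fixes one of them.

\begin{definition}
When $\kappa>0$, a presentation is in \emph{normal form} if
\begin{equation}\label{eq:normal}
D(\zeta)=a_0+\sum_{j=1}^me^{-\gamma_j\zeta}a_j+e^{-\kappa\zeta}y(\zeta),\qquad0=\gamma_0<\dots<\gamma_m<\kappa,
\end{equation}
where $(a_j)$ is a chain and $y$ is a bounded family in $N_m$. When $\kappa=0$, we ask only that $D_\infty$ be semistable.
\end{definition}

\subsection{Approximate solutions}

\begin{proposition}\label{prop:model}
A presentation in normal form has an adapted metric $h_0$ with the following properties. The form $F^\circ$ and its covariant derivatives are $O(t^{-2})$ in the metric $dt\wedge d\theta+\omega_\Sigma$, and
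\[|K_V|+|K_H|\le Ce^{-2\kappa t}t^{-2}.\]
In particular, $F^\circ\in L^2$ and $K\in L^1$ for the metric of $X$.
\end{proposition}

\begin{proof}
We construct an equivariant gauge transformation $g(\zeta)$, not holomorphic in $\zeta$, and put $h_0=h_\Sigma(g\,\cdot,g\,\cdot)$. If $\kappa=0$, apply (B) to $D_\infty$ and take $g=t^\eta$. Then $g\cdot D=D_\infty^{\mathrm{gr}}+O(t^{-2})$, so $K_V=O(t^{-2})$.

Suppose that $\kappa>0$. For small complex parameters $\eps=(\eps_1,\dots,\eps_j)$ and small $x\in N_j$, put
\[D_j(\eps;x)=a_0+\eps_1\bigl(a_1+\dots+\eps_j(a_j+x)\cdots\bigr),\qquad D_0(x)=a_0+x.\]
Smoothness in $\eps_i$ will mean smoothness in polar coordinates, up to $|\eps_i|=0$. We claim that there are smooth families of gauge transformations $g_j(\eps;x)$ and of Hermitian elements $\rho_j(\eps;x)\in\g_j$, equivariant under the unitary group of $\g_j$, such that
\begin{equation}\label{eq:stage}
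K_V(g_j\cdot D_j)=|\eps_1\cdots\eps_j|^2\rho_j .
\end{equation}
Moreover, $g_j=1+O(|x|^2)$ and $\rho_j=\nu_j(x)+O(|x|^3)$ when all $|\eps_i|=0$.

For $j=0$, we solve $K_V(e^u\cdot(a_0+x))\in\g_0$ for a Hermitian $u\perp\g_0$. The implicit function theorem applies, as the linearisation is the Laplacian. Since $x$ is harmonic, $u=O(|x|^2)$, and \eqref{eq:quadratic} gives the expansion of $\rho_0$.

Assume the claim for $j$. At $x=0$, the operator $g_j\cdot D_j$ is fixed by the unitary group of $\g_j$. So \eqref{eq:quadratic} shows that $\rho_j$ and its first derivative in $x$ vanish at $x=0$. This holds first when all $\eps_i\ne0$, and then for all $\eps$ by continuity. Therefore
\[\tilde\rho(y)=|\eps_{j+1}|^{-2}\rho_j(\eps;\eps_{j+1}y)\]
is smooth in all variables, and equals $\nu_j(y)$ when all $|\eps_i|=0$.

If $j<m$, we solve $\tilde\rho(e^u\cdot(a_{j+1}+x))\in\g_{j+1}$ for a Hermitian $u\in\g_j\ominus\g_{j+1}$. The linearisation has the positive definite quadratic form $2\|[u,a_{j+1}]\|^2$. Let $\rho_{j+1}$ be the resulting value of $\tilde\rho$, and put
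\[g_{j+1}=g_j\bigl(\eps;\eps_{j+1}e^u\cdot(a_{j+1}+x)\bigr)\,e^u.\]
As $e^u$ fixes $a_0,\dots,a_j$, equation \eqref{eq:stage} holds for $j+1$. The definition of $N_{j+1}$ gives $\nu_j(a_{j+1}+x)=\nu_j(x)$. So when all $|\eps_i|=0$, we have $u=O(|x|^2)$ and $\rho_{j+1}=\nu_{j+1}(x)+O(|x|^3)$. This proves the claim.

Now put $\gamma_{m+1}=\kappa$ and $\eps_j=e^{-(\gamma_j-\gamma_{j-1})\zeta}$. Apply (B) to the limit of $y(\zeta)$, so that $t^\eta\cdot y=y^{\mathrm{gr}}+O(t^{-2})$. Define
\[g=g_m(\eps;\eps_{m+1}\,t^\eta\cdot y)\,t^\eta.\]
Uniqueness in the implicit function theorem makes $g$ equivariant. Since $\nu_m(y^{\mathrm{gr}})=0$,
\[K_V(g\cdot D)=e^{-2\kappa t}\tilde\rho(t^\eta\cdot y)=O(e^{-2\kappa t}t^{-2}).\]
Also $g_m-1$ decays exponentially, together with its derivatives.

In both cases $d(h_0,h_\Sigma)=O(\log t)$. In the unitary gauge given by $g$, the Chern connection is $A\pm i\eta t^{-1}d\theta+O(t^{-2})$, with the same bound on all derivatives of the error. Here $A$ is pulled back from a Hermite--Einstein connection on $\Sigma$ for which $\eta$ is parallel. The remaining bounds follow.
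\end{proof}

\subsection{Existence of normal forms}

\begin{proposition}\label{prop:normal}
An admissible parabolic bundle has a presentation in normal form.
\end{proposition}

\begin{proof}
We may assume that $\kappa>0$. Let $\gamma_0<\dots<\gamma_m$ be the elements of $\Gamma$ below $\kappa$. Suppose inductively that
\[D=\sum_{i<j}e^{-\gamma_i\zeta}a_i+e^{-\gamma_j\zeta}y(\zeta),\]
where $j\le m$, the $a_i$ form a chain, and $y\in N_{j-1}$ has limit $y_\infty$. We show that $y_\infty$ is semisimple. Its socle defines a constant subbundle $S$ of order $\gamma_j$. Let $p(\zeta)$ be the projection onto $S$ along a complement, so that $[D,p]=o(e^{-\gamma_jt})$.

With $\eps_i$ as above, write $D=a_0+x_0$, $x_{i-1}=\eps_i(a_i+x_i)$ and $x_{j-1}=\eps_jy$. Then $x_i\in N_i$ tends to zero. Put $p_0=p$, and let $p_{i+1}$ be the orthogonal projection of $p_i$ to $\g_i$. For $q=p_i-p_{i+1}$,
\[[a_i+x_i,p_i]=[a_i,q]+[x_i,q]+[x_i,p_{i+1}].\]
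The first term on the right is orthogonal to $N_i$, and has norm at least $c\|q\|$. The second is $o(\|q\|)$, and the third lies in $N_i$. So $q$ and $[x_i,p_{i+1}]$ are bounded by a multiple of the left side. By induction on $i<j$, they are $o(e^{-(\gamma_j-\gamma_i)t})$.

It follows that $p-p_j\to0$ and $[y,p_j]\to0$. Thus the limit of $p$ lies in $\g_{j-1}$ and commutes with $y_\infty$. The socle of $y_\infty$ is therefore a direct summand, which means that $y_\infty$ is semisimple. By (B), we may take $a_j=y_\infty$ as the next term of the chain. By (A), we may arrange that $y-a_j\in N_j$. The next exponent is at least $\gamma_{j+1}$, or at least $\kappa$ if $j=m$.
\end{proof}

For the extension theorem, we need to produce a normal form when no admissible structure is given. Let $\cO=\C\{z\}$, and let $\KK$ be its field of fractions.

\begin{lemma}\label{lem:lattice}
Consider a set of matrices over $\KK$ whose pole orders are bounded. If all their products have trace in $\cO$, then they preserve an $\cO$-lattice.
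\end{lemma}

\begin{proof}
In the irreducible case, they generate a simple $\KK$-algebra, whose trace form is non-degenerate. The $\cO$-algebra which they generate contains a lattice in it and lies in the dual lattice. So it is a finite $\cO$-module, and the result follows. In general, apply this to the factors of a composition series, and rescale the factors so that the off-diagonal blocks have no poles.
\end{proof}

\begin{proposition}\label{prop:reduction}
Let $T$ be a holomorphic bundle near $\{z=0\}\times\Sigma$, whose restriction $T_0$ to $z=0$ is semistable of slope $\mu$. On a finite cover, a gauge transformation which is meromorphic in $z$ puts $T$ in normal form, with $\m=1$.
\end{proposition}

\begin{proof}
Again assume that $\kappa>0$. Let $y(z)\in N_j$ be holomorphic at $z=0$. Apply (B) to $y(0)$, and put $a_{j+1}=y(0)^{\mathrm{gr}}$. Acting by $e^{\tau\eta}$ for large $\tau$ brings $y(0)$ close to $a_{j+1}$. Then (A) changes $y$ to $a_{j+1}+x(z)$, with $x\in N_{j+1}$. The map in (A) is holomorphic and commutes with $e^{i\tau\eta}$, so $x(0)$ has negative weights and is nilpotent.

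Start with $j=-1$ and the family $T$. At a general stage we have $D=\sum_{i\le j}z^{\gamma_i}a_i+z^{\gamma_j}x(z)$, with $x\in N_j$ and $x(0)$ nilpotent. The ring of $G_j$-invariants on $N_j$ is generated by finitely many traces of cycles \cite{LP}. Let $\ell>0$ be the least ratio of the order of vanishing of such a trace on $x$ to its degree. If all traces vanish identically, let $\ell$ be a large integer. Pass to a cover if $\ell$ is not an integer.

Apply Lemma~\ref{lem:lattice} to the arrows of $z^{-\ell}x$ and the vertex idempotents. It gives an element of $G_j(\KK)$ which changes $x$ to $z^\ell y$, with $y$ holomorphic. If $\gamma_j+\ell\ge\kappa$, we have reached a normal form. Otherwise $y(0)$ is not nilpotent, and the first paragraph extends the chain by a non-zero $a_{j+1}$.

If $\g_{j+1}=\g_j$, then $\langle\,\cdot\,,a_{j+1}\rangle$ is a linear invariant which has order $\ell$ on $x$, so no cover was needed at that step. Hence only finitely many covers are taken. After the last of them, each step raises the exponent by at least one, and so the process stops.
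\end{proof}

\section{Extension across the fibre at infinity}\label{sec:extension}

\begin{definition}
A Hermitian holomorphic bundle on $Z\times\Sigma$ is \emph{tame} if $F^\circ\in L^2$, $K\in L^1$, and $F^\circ$ and each of its covariant derivatives are bounded.
\end{definition}

Finite energy instantons are tame by $\eps$-regularity \cite{Uhl}, and so are the metrics of Proposition~\ref{prop:model}. For a tame bundle, $F^\circ$ tends to zero. Thus the connections on $E_w=E|_{\{w\}\times\Sigma}$ are precompact modulo gauge, and their limits at infinity are Hermite--Einstein. On balls of a fixed radius, $E$ has holomorphic frames in which $h$, $h^{-1}$ and their derivatives are uniformly bounded. We call these \emph{bounded frames}.

\begin{theorem}\label{thm:extension}
A tame bundle $(E,h)$ has a unique parabolic extension $E_*$ to which $h$ is adapted. The bundle $\Gr E_*$ is semistable.
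\end{theorem}

We first reduce the problem to a single slice $Z\times\{x\}$. We then show that either $E$ is an extension of tame bundles of smaller rank, or $h$ can be compared with a model metric.

\subsection{Reduction to a slice}

\begin{lemma}\label{lem:theta}
There is a holomorphic bundle $U$ on $\Sigma$ such that $\db$ on $E_w\otimes U$ is invertible for large $t$, with uniformly bounded inverse.
\end{lemma}

\begin{proof}
For each semistable $E'$, there is a non-zero $U$ with $H^*(E'\otimes U)=0$ \cite{Fal}. By compactness, finitely many bundles $U_j$ suffice for all Hermite--Einstein connections of the given rank and degree. Taking multiples, we may assume that they have the same rank $r$. Choose their metrics so that $c_1(U_j)+\frac r2c_1(T\Sigma)=-r\mu\,\omega_\Sigma$ as forms.

Let $\vartheta_j(w)$ be the regularised determinant of $\db^*\db$ on $E_w\otimes U_j$. It is a continuous gauge invariant function of the connection, and vanishes exactly when $\db$ is not invertible. Thus $\max_j\log\vartheta_j=O(1)$. We discard any $\vartheta_j$ which vanishes identically.

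Each $\vartheta_j$ is the squared Quillen norm of the canonical holomorphic section of a determinant line. Up to a universal constant, the curvature of this line is the degree two part of $\int_\Sigma\operatorname{ch}(E\otimes U_j)\operatorname{td}(\Sigma)$ \cite{Qui,BGS}. By our choice of metrics, this is a multiple of $\int_\Sigma\tr(F^\circ\wedge F^\circ)$ which does not depend on $j$. It is moderate and integrable.

By Lemma~\ref{lem:potential}(i), there is therefore one function $\varphi=o(t)$ such that each $v_j=\log\vartheta_j+\varphi$ is locally $\log|f|^2$, with $f$ holomorphic. By Lemma~\ref{lem:potential}(ii), there are finitely many zeros. So $v_j$ is eventually harmonic and at most $o(t)$, whence $v_j=c_jt+O(1)$. If $c_j$ is largest, then $\log\vartheta_j\ge\max_i\log\vartheta_i-O(1)$ is bounded below. By precompactness, we may take $U=U_j$.
\end{proof}

The inverse of $\db$ on $E_w\otimes U$ is given by the \emph{Szeg\H{o} kernel} $\mathsf S_w(x,y)$. This is holomorphic in $(w,x,y)$ for $x\ne y$, and has a simple pole along the diagonal with residue the identity.

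\begin{remark}\label{rem:kernel}
Conversely, suppose that $E'$ has slope $\mu$ and that $E'\otimes U$ has a kernel with these properties. It gives a right inverse to $\db$, so $H^1(E'\otimes U)=0$. The Euler characteristic is zero, so $H^0(E'\otimes U)=0$. A subbundle of larger slope would give a section, so $E'$ is semistable.
\end{remark}

Fix $x_0\in\Sigma$, and let $(\cV,k)$ be the restriction of $(E,h)$ to $Z\times\{x_0\}$.

\begin{lemma}\label{lem:szego}
There is a finite cover of $\Sigma$ by discs $\Omega_\alpha$, with holomorphic isomorphisms $\phi_\alpha$ from the pullback of $\cV$ to $E|_{Z\times\Omega_\alpha}$ which are bounded, with bounded inverses.

Let $\cG$ be the set of endomorphisms of $\cV$ consisting of the transition functions $\phi_\alpha(x)^{-1}\phi_\beta(x)$ and the components of $\phi_\alpha(x)^{-1}\mathsf S(x,y)\phi_\beta(y)$, for $x\ne y$. Then the $\phi_\alpha$ identify the $\cG$-invariant subspaces of $\cV_w$ with the subbundles of $E_w$ of slope $\mu$.
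\end{lemma}

\begin{proof}
Fix a finite atlas of $\Sigma$, with trivialisations of $U$. The kernel then has components $\mathsf S^{ij}(x,y)\colon E_{(w,y)}\to E_{(w,x)}$. One obtains $\mathsf S(\cdot,y)$ by cutting off a simple pole in a bounded frame and correcting with $\db^{-1}$. Hence $(x-y)\mathsf S^{ij}(x,y)$ is uniformly bounded near the diagonal, and $\mathsf S^{ij}$ is uniformly bounded away from it.

The map $(x-y)\mathsf S^{11}(x,y)$ is the identity at $x=y$. By Cauchy's estimate, it is uniformly invertible for $x$ in a disc of fixed radius about $y$. Cover $\Sigma$ by finitely many smaller such discs. Composing these maps and their inverses along fixed chains of discs starting at $x_0$ gives the $\phi_\alpha$.

If $S\subset E_w$ has slope $\mu$, then $S\otimes U$ has no sections and has Euler characteristic zero. So it has a Szeg\H{o} kernel, which by uniqueness is the restriction of $\mathsf S$. All the maps above therefore preserve $S$. Conversely, an invariant subspace defines a subbundle $S$ preserved by $\mathsf S$. Then $\db$ is invertible on $S\otimes U$, and so $S$ has slope $\mu$.
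\end{proof}

In particular, if one slice of $E$ is regular, then all are.

\begin{lemma}\label{lem:sub}
Let $S\subset E$ be a holomorphic subbundle of fibre slope $\mu$ with $\db\pi\in L^2$. Then $\db\pi$ is bounded, and $S$ and $E/S$ are tame.
\end{lemma}

\begin{proof}
On a disc of radius $\delta$ in $Z$, the $\phi_\alpha$ carry a bounded frame of $\cV$ to bounded frames of $E$. In these frames, $S$ is a holomorphic map $f$ from the disc to a Grassmannian, independent of $x\in\Sigma$. At every $x$ we have $|df|\le C(1+|\db\pi|)$. So the energy of $f$ is as small as we wish, for $\delta$ small and $t$ large. The small energy estimate for holomorphic curves now bounds all derivatives of $f$, and hence of $\pi$. Tameness follows from the Gauss equations.
\end{proof}

\subsection{A dichotomy}

\begin{proposition}\label{prop:dichotomy}
On a finite cover, one of the following holds.
\begin{enumerate}[(a)]
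\item $E$ has a holomorphic subbundle $S$ of fibre slope $\mu$, with $0<\rk S<n$ and $\db\pi\in L^2$.
\item $E\cong W\otimes T$, where $W\subset\cV$ is the image of a moderate holomorphic projection, and $T$ extends across $z=0$ with $T_0$ semistable. For a smooth metric on this extension of $T$, the isomorphism and its inverse are moderate.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\cR$ be the $\KK$-algebra generated by $\cG$. Its elements are germs of moderate holomorphic endomorphisms of $\cV$, so their traces lie in $\KK$. Let $\cJ$ be the kernel of the trace form. This ideal consists of nilpotent endomorphisms, so $\cJ^n=0$. Gram matrices of the trace form have rank at most $n^2$, so $\cR/\cJ$ is finite-dimensional. It is semisimple, since every nil ideal lies in $\cJ$. Finite extensions of $\KK$ are given by covers, so we may assume that $\cR/\cJ$ is a product of matrix algebras over $\KK$.

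Let $\ell\ge0$ be largest with $\cJ^\ell\ne0$. Then $\cJ^\ell$ is a bimodule over $\cR/\cJ$. Choose two factors, possibly equal, of sizes $p,q$ and with matrix units $e_{ij},e'_{ij}$, for which there is a non-zero $\xi\in e_{11}\cJ^\ell e'_{11}$. The elements $\xi_{ij}=e_{i1}\xi e'_{1j}$ span a two-sided ideal. Let $\cS\subset\cV$ be the saturation of the sum of their images, and let $\cQ$ be the quotient of $\cV$ by their common kernel. By Lemma~\ref{lem:szego}, these define a subbundle $S$ and a quotient bundle $Q$ of $E$, both of fibre slope $\mu$.

At a general point, $(e_{i1})$ identifies $(\im\xi)^{\oplus p}$ with $\cS$, and $(\xi e'_{1j})$ identifies $\cQ$ with $(\im\xi)^{\oplus q}$. So the moderate map
\[\cQ^{\oplus p}\to\cS^{\oplus q},\qquad(v_i)_i\mapsto\Bigl(\sum_i\xi_{ij}v_i\Bigr)_j,\]
is generically an isomorphism. Its determinant $\psi$ is a non-zero moderate holomorphic section, over $Z\times\{x_0\}$, of
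\[L=(\det S)^q\otimes(\det Q)^{-p}.\]

The line bundle $L$ has degree zero on the fibres. Its vertical curvature is bounded, because $S$ and $Q$ are constant in $x$ in bounded frames. Locally over $Z$, we may write its fibre operators as $\db+a(w)$, with $a$ harmonic on $\Sigma$ and holomorphic in $w$. Its metric is then $e^{f(w,x)}$, where $\Delta_\Sigma f$ is bounded. So $f$ differs from its fibre average by $O(1)$. Replacing $f$ by this average gives a globally defined, uniformly equivalent metric on $L|_{Z\times\{x_0\}}$. Its curvature is the fibre average of the horizontal curvature of $L$.

In this metric, $v=\log|\psi|^2$ is at most $Ct$. Apply \eqref{eq:gauss} to $S$ and to the kernel of $E\to Q$. The two second fundamental forms enter with the same sign, and so
\[\Delta v\ge q\int_\Sigma|\db\pi|^2-C\int_\Sigma|K|.\]
By Lemma~\ref{lem:potential}(ii), $\db\pi\in L^2$. If $\cS\ne\cV$, we are in case (a).

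Suppose that $\cS=\cV$. The ideal $\cJ$ and all factors but one annihilate $\cS$, so $\cR=M_p(\KK)$. The matrix units give an isomorphism $\cV\cong W^{\oplus p}$, where $W=\im e_{11}$, and it is moderate with moderate inverse. The elements of $\cG$ become $p\times p$ matrices with bounded pole orders. All their products have bounded trace. By Lemma~\ref{lem:lattice}, after a meromorphic change of basis they are holomorphic at $z=0$. The transition functions now define $T$. The Szeg\H{o} kernel extends to $z=0$, so $T_0$ is semistable by Remark~\ref{rem:kernel}. This is case (b).
\end{proof}

\subsection{Comparison with a model}

\begin{lemma}\label{lem:reference}
In case (b), on a finite cover, $E$ has a tame metric $h_0$ with $d(h,h_0)=O(t)$ whose curvature is integrable on every slice.
\end{lemma}

\begin{proof}
Propositions~\ref{prop:reduction} and~\ref{prop:model} give a model metric $h_T$ on $T$, at distance $O(t)$ from a smooth metric. Sections of $W$ define holomorphic maps $T\to E$, and sections of $W^*$ define holomorphic maps $E\to T$. Let $k_1$ and $k_2$ be the resulting $L^2(\Sigma)$-metrics on $W$ and $W^*$. They lie within $O(t)$ of $k|_W$ and its dual. Their curvatures are moderate, by Cauchy's estimates in bounded frames.

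Put $\varrho=\int_\Sigma(|K_h|+|K_{h_T}|)$, which lies in $L^1(Z)$. For a local holomorphic section $f$ of $W$, we have $\sup_\Sigma|f|\le C|f|_{k_1}$, since the vertical curvatures are bounded. Integrating the Bochner formula for $f$ over $\Sigma$ gives
\[\Delta|f|^2_{k_1}\ge-C\varrho\,|f|^2_{k_1}.\]
Choosing $f$ with vanishing covariant derivative at a given point, we find that $K_{k_1}\le C\varrho$. In the same way $K_{k_2}\le C\varrho$.

The function $v=\log(\det k_1\det k_2)$ is $O(t)$, and $\Delta v=-\tr K_{k_1}-\tr K_{k_2}$. By Lemma~\ref{lem:potential}(ii), this is integrable. Together with the two upper bounds, this makes $K_{k_1}$ integrable. So $k_1$ lies within $o(t)$ of a flat metric $k_\infty$, by Lemma~\ref{lem:regular}(i). Take $h_0=k_\infty\otimes h_T$.
\end{proof}

The model need not be adapted to the same parabolic structure as $h$. The next lemma deals with the difference.

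\begin{lemma}\label{lem:compare}
If $h_0$ is as in Lemma~\ref{lem:reference}, then the slices of $(E,h)$ are regular.
\end{lemma}

\begin{proof}
Write $h=h_0e^s$. By Cauchy's estimates, the derivatives of $e^{\pm s}$ are moderate. So by Lemmas~\ref{lem:subharmonic} and~\ref{lem:potential}, the fibre average of $\sigma_j$ has a Laplacian of finite mass, and its ratio to $t$ converges uniformly.

The oscillation of $\sigma_j$ on the fibres is bounded. Indeed, $e^{\sigma_j/2}$ is the operator norm of the identity map $\Lambda^j(E,h_0)\to\Lambda^j(E,h)$. This is a holomorphic section of a bundle whose curvature tends to zero. On any sequence of fibres tending to infinity, normalise its supremum to one. A subsequence then converges to a holomorphic section of a flat unitary bundle, and such a section is parallel. We conclude that $\lambda_j=c_jt+o(t)$ uniformly, for some constants $c_j$.

For large $t$, let $\Pi_c$ be the spectral projection of $s$ for the eigenvalues with $c_j=c$. It is smooth, and is orthogonal for both metrics. Put
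\[\db_1=\sum_c\Pi_c\circ\db\circ\Pi_c,\qquad b=\db-\db_1,\]
so that $b$ is moderate. Suppose that $c_j>c_{j+1}$, and let $\pi$ be the projection onto the top $j$ eigenspaces. Subtracting \eqref{eq:gauss} for the two metrics gives
\[\Delta\sigma_j=\bigl(|b'|^2_h-|b'|^2_{h_0}\bigr)+\bigl(|b''|^2_{h_0}-|b''|^2_h\bigr)-\tr\pi(K_h-K_{h_0}).\]
Since the spectral gap tends to infinity, the first term in each bracket is eventually at least twice the second. The finite mass of $\Delta\int_\Sigma\sigma_j$ therefore shows that $b$ lies in $L^2$ for both $h$ and $h_0$. Choose a slice on which this remains true.

On this slice, the curvature of $(\db_1,h_0)$ is bounded by $|F_{h_0}|+C|b|^2_{h_0}$, which is moderate and integrable. For $0<\tau<1$, put
\[h_\tau=h_0\exp\Bigl(\tau t\sum_cc\,\Pi_c\Bigr).\]
As $t$ is harmonic, $(\db_1,h_\tau)$ has the same curvature, and so is regular.

A block of $b$ which lowers $c$ has exponentially smaller norm for $h_\tau$ than for $h_0$. A block which raises $c$ has exponentially smaller norm for $h_\tau$ than for $h$. Hence $\int e^{\delta t}|b|^2_{h_\tau}<\infty$ for some $\delta>0$, and $(\db,h_\tau)$ is regular by Lemma~\ref{lem:regular}(iii). Finally, $d(h,h_\tau)\le C(1-\tau)t+o(t)$. We let $\tau\to1$ and apply Lemma~\ref{lem:regular}(ii).
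\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:extension}]
We show by induction on $n$ that the slices of a tame bundle are regular. By Lemma~\ref{lem:regular}(ii), we may pass to covers. Case (b) of Proposition~\ref{prop:dichotomy}, which includes $n=1$, is Lemma~\ref{lem:compare}.

In case (a), the slices of $S$ and $E/S$ are regular, by Lemma~\ref{lem:sub} and induction. Choose a slice on which $\db\pi\in L^2$, and multiply the metric on the summand $S$ by $e^{-\eps t}$. Lemma~\ref{lem:regular}(iii), with $\db_1$ the split holomorphic structure, shows that the new metric is regular. Now let $\eps\to0$ and use Lemma~\ref{lem:regular}(ii).

Thus $\cV$ has a flat metric $k_\infty$ with $d(k,k_\infty)=o(t)$, and an orthogonal holomorphic frame with $|e_i|=|z|^{c_i}$. In the parallel frame $z^{-c_i}e_i$, the elements of $\cG$ are equivariant and $O(e^{o(t)})$, locally uniformly in $x$ and $y$. So they are bounded and converge. In the frame $e_i$, the transition functions and their inverses therefore extend across $z=0$, where they preserve the flag defined by the weights $c_i$. This defines a parabolic bundle $E_*$ to which $h$ is adapted. The Szeg\H{o} kernels converge to a kernel for $\Gr E_*$, which is then semistable by Remark~\ref{rem:kernel}. Uniqueness was noted in Section~\ref{sec:parabolic}.
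\end{proof}

\section{The correspondence}\label{sec:correspondence}

We return to $X=B\times\Sigma$. By Theorem~\ref{thm:extension}, a finite energy instanton determines a parabolic bundle $E_*$.

\begin{theorem}\label{thm:main}
The parabolic bundle of a finite energy instanton is admissible, and is polystable of parabolic degree zero. Conversely, every such parabolic bundle has an adapted metric with $K=0$ and finite energy, which is unique up to automorphisms of $E_*$.
\end{theorem}

This is a restatement of Theorem~\ref{thm:intro-main}.

\subsection{Necessity of admissibility}

The following argument is the trace of \eqref{eq:lam} against a projection, carried out for the exact equation.

\begin{proposition}\label{prop:necessary}
The parabolic bundle of a finite energy instanton is admissible.
\end{proposition}

\begin{proof}
We already know that $\Gr E_*$ is semistable. Let $S$ be a subbundle of order $\gamma<\kappa$, which we take to be constant. Then $b''$ is vertical, and $|b''|_h=O(e^{-(\gamma+2\delta)t})$ for some $\delta>0$ with $\gamma+\delta<\kappa$. Put
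\[v=\int_\Sigma\log\frac{\det h|_S}{\det h_\Sigma|_S}.\]
This is a function on $Z$, and it is $o(t)$ because $h$ is adapted.

Integrate \eqref{eq:gauss} over $\Sigma$. The vertical curvature of $S$ contributes nothing, as $S$ has slope $\mu$. The horizontal curvature contributes $-\Delta v$. Since $K=0$,
\[c\,e^{-2\kappa t}(\partial_t^2+\partial_\theta^2)v=\|b'\|^2_{L^2(\Sigma)}-\|b''\|^2_{L^2(\Sigma)}\]
for a constant $c>0$. If $\|b'\|\ge e^{-(\gamma+\delta)t}$ for all large $t$, then the circle mean of $v$ grows exponentially, which is impossible. So Lemma~\ref{lem:split} provides a complement.
\end{proof}

\subsection{The parabolic degree}

\begin{proposition}\label{prop:degree}
Let $h$ be adapted to $E_*$ and tame on each end. Let $S\subset E$ be a saturated subsheaf over $X$. Then $\db\pi\in L^2$ if and only if $S$ has fibre slope $\mu$ and extends to a saturated subsheaf $\bar S\subset\bar E$. In that case,
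\[2\pi\pardeg\bar S=\int_X\bigl(\tr(\pi K)-|\db\pi|^2\bigr).\]
\end{proposition}

\begin{proof}
The sheaf $S$ is a subbundle outside a discrete set. If $\db\pi\in L^2$, apply the Gauss equation on a sequence of fibres along which $\|\db\pi\|_{L^2(\Sigma)}\to0$. This shows that $S$ has fibre slope $\mu$. Under either hypothesis, then, Lemma~\ref{lem:szego} describes $S$ on each end by a subbundle $\cS\subset\cV$. This holds first away from a discrete set of fibres, and then everywhere by saturation. The sheaf $S$ extends exactly when $\cS$ is meromorphic in the frame $e_i$. In that case $\bar S$ is a subbundle near $z=0$, with induced weights independent of $x\in\Sigma$.

If $\db\pi\in L^2$, then $S$ is tame by Lemma~\ref{lem:sub}, so $\cS$ is regular. It is therefore spanned by moderate holomorphic sections, and these are meromorphic.

Conversely, suppose that $S$ extends. Choose a smooth metric $g$ on $\det\bar S$, and put $v=\int_\Sigma\log(\det h|_S/g)$. On an end where the induced weights sum to $c$, we have $v=-2ct+o(t)$. Equation \eqref{eq:gauss} holds across the isolated singularities of $\pi$ as an equation of distributions. It gives
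\[\int_\Sigma\bigl(\tr(\pi K)-|\db\pi|^2\bigr)=\int_\Sigma K_H(g)-\Delta v.\]
By Lemma~\ref{lem:potential}(ii), $\db\pi\in L^2$ and $\bar v'\to-2c$. We now integrate over $B$. The first term on the right gives $2\pi$ times the degree of $\bar S$ along $\bar B$, and each end adds $2\pi c$.
\end{proof}

\subsection{Existence}

\begin{proposition}\label{prop:existence}
An admissible stable parabolic bundle of parabolic degree zero has an adapted metric with $K=0$ and finite energy.
\end{proposition}

\begin{proof}
By Propositions~\ref{prop:normal} and~\ref{prop:model}, we may choose a metric $h_0$ which is a model on each end. We first correct its determinant. The line bundle $\det\bar E$ has a metric with $iF=2\pi n\mu\,\omega_\Sigma+\alpha+\beta$. Here $\alpha$ is a sum of products of harmonic one-forms on $\bar B$ and $\Sigma$, and $\beta$ is pulled back from $\bar B$. Since $\pardeg E_*=0$, we can remove $\beta$ over $B$ by a conformal factor with the logarithmic singularities prescribed by the weights. The form $\alpha$ is anti-self-dual and lies in $L^2(X)$. Rescale $h_0$ to have this determinant. It remains adapted and tame, and its mean curvature $K_0$ is trace-free and obeys the bound in Proposition~\ref{prop:model}.

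Let $X_R$ be obtained by cutting each end at $t=R$. Let $h_R=h_0e^{s_R}$ solve $K=0$ on $X_R$, with $s_R=0$ on the boundary. Then $\tr s_R=0$. Put $m_R=\sup_{X_{t_0}}d(h_R,h_0)$. The function $\Delta\log t$ is a negative multiple of $e^{-2\kappa t}t^{-2}$, so Lemma~\ref{lem:subharmonic} and the maximum principle give
\begin{equation}\label{eq:barrier}
d(h_R,h_0)\le m_R+C\log t\qquad(t_0\le t\le R).
\end{equation}

Suppose that $m_R\to\infty$ along a sequence, and put $u_R=s_R/m_R$. We follow \cite[Lemmas 5.4--5.7]{Sim88}. Let $\Psi(x,y)=(e^{y-x}-1)/(y-x)$, and let $\Psi(s)$ multiply the component of an endomorphism from the $x$-eigenspace of $s$ to the $y$-eigenspace by $\Psi(x,y)$. Pairing the equation with $s_R$ and integrating by parts gives
\[\int_{X_R}\tr(K_0u_R)+\bigl\langle m_R\Psi(m_Ru_R)\db u_R,\db u_R\bigr\rangle=0.\]
Since $|K_0|\log t$ is integrable, \eqref{eq:barrier} provides an integrable bound for the first integrand, uniformly in $R$. As $m\to\infty$, the function $m\Psi(mx,my)$ increases to $(x-y)^{-1}$ if $x>y$, and to $+\infty$ otherwise.

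A subsequence of the $u_R$ thus converges weakly in $W^{1,2}_{\mathrm{loc}}$ to a bounded trace-free $u$. The mean value inequality for $d(h_R,h_0)$ on $X_{t_0+1}$ shows that $u\ne0$. For every positive continuous function $\Phi$ lying strictly below the limit just described, lower semicontinuity on compact sets gives
\[\int_X\tr(K_0u)+\langle\Phi(u)\db u,\db u\rangle\le0.\]
So the components of $\db u$ with $x\le y$ vanish. It follows that $u$ has constant eigenvalues $l_1<\dots<l_q$, with $q\ge2$. It also follows that the projection $\pi_j$ onto the first $j$ eigenspaces is weakly holomorphic, that $\db\pi_j\in L^2$, and that
\[\sum_{j<q}(l_{j+1}-l_j)\int_X\bigl(\tr(\pi_jK_0)-|\db\pi_j|^2\bigr)\ge0.\]
By the regularity theorem of \cite{UY}, each $\pi_j$ defines a saturated subsheaf. Proposition~\ref{prop:degree} now contradicts stability.

Hence $m_R$ is bounded. A subsequence of the $h_R$ converges to a metric $h$ with $K=0$, and $h$ is adapted by \eqref{eq:barrier}.

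It remains to bound the energy. On $\{R-1\le t\le R\}$, equation \eqref{eq:barrier} and a barrier quadratic in $t$ give $d(h_R,h_0)\le C(R-t)\log R$. So $|\partial_ts_R|\le C\log R$ on the boundary. The two Chern connections differ by $A=e^{-s_R}\partial_{h_0}e^{s_R}$, which restricts to $\frac i2\partial_ts_R\,d\theta$ on the boundary. In the Chern--Simons form, the terms of degree two and three in $A$ therefore vanish there. This leaves
\[\Bigl|\int_{X_R}\tr(F^\circ_{h_R})^2-\tr(F^\circ_{h_0})^2\Bigr|=2\Bigl|\int_{\partial X_R}\tr(A\wedge F^\circ_{h_0})\Bigr|\le CR^{-2}\log R.\]
Since $F^\circ_{h_R}$ is anti-self-dual, $\tr(F^\circ_{h_R})^2$ is a positive multiple of its energy density. As $F^\circ_{h_0}\in L^2$, these energies are bounded, and Fatou's lemma completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The parabolic bundle of a finite energy instanton is admissible by Proposition~\ref{prop:necessary}. By Proposition~\ref{prop:degree}, it has parabolic degree zero, and every saturated subsheaf of fibre slope $\mu$ has $\pardeg\bar S\le0$. If equality holds, then $\pi$ is parallel, so the instanton and its parabolic bundle both split. Induction on the rank gives polystability.

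For the converse, apply Proposition~\ref{prop:existence} to each stable summand.

Finally, let $h$ and $he^s$ be adapted solutions. Their distance is subharmonic and $o(t)$. Comparison with $\eps t$ on the ends shows that such a function attains its maximum, and so is constant. The same then applies to the bounded function $\tr e^s$, whose Laplacian is non-negative and vanishes only where $\db e^s=0$. So $e^{s/2}$ is a holomorphic automorphism which is bounded, with bounded inverse. It is therefore an automorphism of $E_*$, and it relates the two metrics.
\end{proof}

\subsection{Instantons on the plane}

\begin{proof}[Proof of Corollary~\ref{cor:plane}]
In (i), there are no subsheaves of smaller rank with slope $\mu$. So $\Gr E_*$ is semistable exactly when there is a single weight $c$ and $\bar E$ is stable at infinity. The other conditions are then vacuous, except that the degree of $\bar E$ along $\PP^1$ must equal $-nc$. Exactly one twist of $\bar E$ has degree in $(-n,0]$.

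In (ii), $\Gamma=\Z_{\ge0}$ and $\kappa=1$. So admissibility says precisely that $\bar E$ is polystable at infinity. The determinant connection is trivial exactly when $\det\bar E$ is, by the theorem in rank one.
\end{proof}

\begin{example}\label{ex:interval}
Let $B=\C$, let $\Sigma$ have genus at least two, and let $L$ have degree zero with $L^2$ non-trivial. Choose rational sections $f_\pm$ of $L^{\pm2}$ whose principal parts at a point $x_0$ define non-zero classes $\alpha_\pm\in H^1(L^{\pm2})$. Reglue $L\oplus L^{-1}$ around $x_0$ by
\[\begin{pmatrix}1&x_+f_+\\0&1\end{pmatrix}\begin{pmatrix}1&0\\x_-f_-&1\end{pmatrix}.\]
This is an algebraic family over $\C^2$, equivariant for the diagonal torus. Its Dolbeault operators have off-diagonal entries $x_\pm(\alpha_\pm+O(x_+x_-))$, and their diagonal entries vary by $O(x_+x_-)$.

Put $x_\pm=z^q$ for an integer $q\ge2$, where $z$ is the inverse of the coordinate on $B$. Extend the result to an algebraic bundle on $\PP^1\times\Sigma$, and let $E$ be its restriction to $\C\times\Sigma$. For small $z\ne0$, the fibre is stable. Otherwise a line subbundle of degree zero would be the graph of a small map $f$ over $L^{\mp1}$, satisfying
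\[\db f+z^q\alpha_\pm=O(|z|^q|f|+|z|^{2q}).\]
Taking harmonic parts, dividing by $z^q$ and letting $z\to0$ would give $\alpha_\pm=0$.

For $2|c|<q$, conjugation by $\operatorname{diag}(z^c,z^{-c})$ gives a presentation with $x_\pm=z^{q\pm2c}$. After a common shift of the weights, this is a parabolic extension $E^c_*$ of $E$ of parabolic degree zero. It is stable, because the general fibre is stable. Its graded bundle is $L\oplus L^{-1}$, which is polystable.

Put $\gamma=q-2|c|$. If $\gamma\ge1$, all truncations of order less than one are constant, and $E^c_*$ is admissible. If $\gamma<1$, one of $L^{\pm1}$ is a subbundle of order $\gamma$, and the corresponding class $\alpha_\pm$ obstructs a complement. So $E^c_*$ comes from a finite energy instanton exactly when
\[|c|\le\frac{q-1}{2}.\]
These instantons have structure group $SU(2)$. They are pairwise inequivalent, since every automorphism of $E$ is scalar.
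\end{example}

\begin{thebibliography}{Moc20}

\bibitem[BB03]{BB} D. Ben-Zvi and I. Biswas, \emph{Theta functions and Szeg\H{o} kernels}, Int. Math. Res. Not. (2003), 1305--1340.

\bibitem[BJ01]{BJ} O. Biquard and M. Jardim, \emph{Asymptotic behaviour and the moduli space of doubly-periodic instantons}, J. Eur. Math. Soc. 3 (2001), 335--375.

\bibitem[BGS88]{BGS} J.-M. Bismut, H. Gillet and C. Soul\'e, \emph{Analytic torsion and holomorphic determinant bundles I--III}, Comm. Math. Phys. 115 (1988).

\bibitem[Don85]{Don85} S. K. Donaldson, \emph{Anti self-dual Yang--Mills connections over complex algebraic surfaces and stable vector bundles}, Proc. London Math. Soc. 50 (1985), 1--26.

\bibitem[Don92]{Don92} S. K. Donaldson, \emph{Boundary value problems for Yang--Mills fields}, J. Geom. Phys. 8 (1992), 89--122.

\bibitem[DS94]{DS} S. Dostoglou and D. Salamon, \emph{Self-dual instantons and holomorphic curves}, Ann. of Math. 139 (1994), 581--640.

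\bibitem[Fal93]{Fal} G. Faltings, \emph{Stable $G$-bundles and projective connections}, J. Algebraic Geom. 2 (1993), 507--568.

\bibitem[Guo96]{Guo} G.-Y. Guo, \emph{Yang--Mills fields on cylindrical manifolds and holomorphic bundles I, II}, Comm. Math. Phys. 179 (1996).

\bibitem[JW18]{JW} A. Jacob and T. Walpuski, \emph{Hermitian Yang--Mills metrics on reflexive sheaves over asymptotically cylindrical K\"ahler manifolds}, Comm. Partial Differential Equations 43 (2018), 1566--1598.

\bibitem[Kin94]{Kin} A. D. King, \emph{Moduli of representations of finite dimensional algebras}, Quart. J. Math. 45 (1994), 515--530.

\bibitem[Kir85]{Kir} F. Kirwan, \emph{Partial desingularisations of quotients of nonsingular varieties and their Betti numbers}, Ann. of Math. 122 (1985), 41--85.

\bibitem[Lam25]{Lam} S. T. Lam, \emph{Canonical metrics on families of vector bundles}, arXiv:2512.04017.

\bibitem[LP90]{LP} L. Le Bruyn and C. Procesi, \emph{Semisimple representations of quivers}, Trans. Amer. Math. Soc. 317 (1990), 585--598.

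\bibitem[Moc14]{Moc14} T. Mochizuki, \emph{Asymptotic behaviour and the Nahm transform of doubly periodic instantons with square integrable curvature}, Geom. Topol. 18 (2014), 2823--2949.

\bibitem[Moc20]{Moc20} T. Mochizuki, \emph{Kobayashi--Hitchin correspondence for analytically stable bundles}, Trans. Amer. Math. Soc. 373 (2020), 551--596.

\bibitem[NS65]{NS} M. S. Narasimhan and C. S. Seshadri, \emph{Stable and unitary vector bundles on a compact Riemann surface}, Ann. of Math. 82 (1965), 540--567.

\bibitem[Owe01]{Owe} B. Owens, \emph{Instantons on cylindrical manifolds and stable bundles}, Geom. Topol. 5 (2001), 761--797.

\bibitem[Qui85]{Qui} D. Quillen, \emph{Determinants of Cauchy--Riemann operators over a Riemann surface}, Funct. Anal. Appl. 19 (1985), 31--34.

\bibitem[Sim88]{Sim88} C. T. Simpson, \emph{Constructing variations of Hodge structure using Yang--Mills theory and applications to uniformization}, J. Amer. Math. Soc. 1 (1988), 867--918.

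\bibitem[Sim90]{Sim90} C. T. Simpson, \emph{Harmonic bundles on noncompact curves}, J. Amer. Math. Soc. 3 (1990), 713--770.

\bibitem[Uhl82]{Uhl} K. Uhlenbeck, \emph{Removable singularities in Yang--Mills fields}, Comm. Math. Phys. 83 (1982), 11--29.

\bibitem[UY86]{UY} K. Uhlenbeck and S.-T. Yau, \emph{On the existence of Hermitian--Yang--Mills connections in stable vector bundles}, Comm. Pure Appl. Math. 39 (1986), S257--S293.

\bibitem[VW16]{VW} S. Venugopalan and C. Woodward, \emph{Classification of affine vortices}, Duke Math. J. 165 (2016), 1695--1751.

\bibitem[Weh06]{Weh} K. Wehrheim, \emph{Energy identity for anti-self-dual instantons on $\C\times\Sigma$}, Math. Res. Lett. 13 (2006), 161--166.

\bibitem[Zha24]{Zha} J. Zhang, \emph{Hermitian--Yang--Mills connections on some complete non-compact K\"ahler manifolds}, Math. Ann. 390 (2024).

\end{thebibliography}

\end{document}
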